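\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,latexsym}

\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}\bigskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bB}{{\bf B}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{The onset of the physical vacuum singularity\\ in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The front between an isentropic gas and vacuum moves at constant velocity when the sound speed is smooth, and is accelerated when it displays Liu's physical singularity. The passage from the first regime to the second one had been described only in one space dimension. We describe it in every dimension, without symmetry, for analytic irrotational data and $1<\gamma<3$.

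Each particle of the front has a waiting time, given by an ODE. If two numbers computed from the data are positive, the flow continues past this time without forming a shock, and remains of class $C^1$ inside the gas. The acceleration of the particle jumps from zero to an explicit positive value, and an accelerated patch spreads along the front. For a gas released from rest, we express the waiting time and the acceleration in terms of the initial sound speed.
\end{abstract}

\section{The isentropic Euler equations}

We study a gas in $\R^d$ whose density $\rho$ and velocity $u$ obey
\begin{equation}\label{eq:euler}
\partial_t\rho+{\rm div}(\rho u)=0,\qquad \partial_t(\rho u)+{\rm Div}(\rho u\otimes u)+\nabla p=0,\qquad p=A\rho^\gamma .
\end{equation}
We assume throughout that $1<\gamma<3$, a range that contains the usual gases and the shallow water equations. With $c=\sqrt{p'(\rho)}$ the sound speed, we write
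$$\kappa=\frac{\gamma-1}2\in(0,1),\qquad k=\frac{1+\kappa}{2\kappa}>1,\qquad \bar c=\frac c\kappa,\qquad h=\frac\kappa2\,\bar c^2 .$$
The function $h$ is the enthalpy. Classical solutions satisfy the symmetric system
\begin{equation}\label{eq:sym}
(\partial_t+u\cdot\nabla)\bar c+\kappa\bar c\,{\rm div}\,u=0,\qquad (\partial_t+u\cdot\nabla)u+\kappa\bar c\nabla\bar c=0 .
\end{equation}

The gas is separated from vacuum by a front $\Gamma(t)$, along which $h=0$. A particle of the front has the acceleration $-\nabla h=g\nu$, where $\nu$ is the outer unit normal and $g\ge0$. This leaves two regimes. If $\bar c$ and $u$ are smooth up to the front, then $g=0$ and the front is made of straight trajectories. Following Serre \cite{Ser}, we say that the flow is {\em smooth up to vacuum}. If instead $h$ is smooth and $\nabla h\ne0$ on the front, then $g>0$. This is the {\em physical singularity} of Liu \cite{Liu}. Each regime has its own existence theory, see \cite{MUK,LY} for the first one and \cite{CS,JM,IT} for the second. These theories preserve the behaviour of $c$ at the front, and therefore say nothing about a change of regime.

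Yet the first regime often cannot last. This was shown by Liu \& Yang \cite{LY} in presence of damping, and by Serre \cite{Ser} without damping. One expects that the front then begins to accelerate \cite{LY,JM2}. Serre asks when this happens, and lists the transition between both regimes as an open problem.

The answers that we know of are one-dimensional. Greenspan \& Butler \cite{GB} gave an asymptotic analysis, and Camassa et al.\ \cite{Cam} found particular shallow water flows. The closest result is due to Jang, Liu \& Masmoudi \cite{JLM}, who constructed self-similar solutions whose front waits for a finite time and then acquires the physical singularity. These are simple waves before the transition, and their gradient jumps across a sonic curve afterwards. In \cite{JLM2}, the same authors construct smooth solutions whose gradient blows up at a stationary front. In several dimensions, Jia \& Luo \cite{JL} treat centered rarefaction waves, whose front with vacuum is a ruled surface.

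We prove that the transition takes place in any dimension, for all analytic irrotational data that satisfy two strict inequalities. The front may be curved and moving, and the waiting time may vary along it, so that both regimes coexist.

The tools are classical. Before the transition we take the two families of characteristics as coordinates, after Lewy \cite{Lew}. The singularity then becomes a degeneracy of the change of variables, as in Alinhac's geometric blow-up \cite{Ali}. After the transition we solve a degenerate Goursat problem, with weights of the kind used in \cite{Wag}. Convergence is obtained by majorants, as for Fuchsian equations \cite{GT}. The main point is that, once the point of transition is blown up, the solution is a convergent power series in the label of the incoming characteristics, uniformly up to the boundary of its domain of determinacy. Its trace on this boundary is analytic, and launches an analytic flow with physical singularity.

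\paragraph{Outline of the paper.} Section \ref{s:wait} defines the waiting time and states the main result, Theorem \ref{th:main}. Section \ref{s:smooth} constructs the flow in the non-accelerated regime, and Section \ref{s:phy} continues it in the accelerated one. We end with the gas released from rest (Theorem \ref{th:rest}) and with clouds of bounded support (Corollary \ref{c:cloud}).

\section{The waiting time}\label{s:wait}

The problem is local near a particle $x_0\in\Gamma(0)$. Our first assumption is
\begin{description}
\item[(A)] Near $x_0$, the functions $\bar c_0$ and $u_0=\nabla\phi_0$ are real analytic, $\nabla\bar c_0(x_0)\ne0$, and the gas occupies the set $\{\bar c_0>0\}$.
\end{description}
It is convenient to solve (\ref{eq:sym}) on both sides of the front, with $\bar c<0$ outside, and to discard the outer part.

Let $y\in\R^{d-1}\mapsto x_0(y)$ be an analytic chart of $\Gamma(0)$ with $x_0(0)=x_0$. As long as the flow is smooth, the front is described by
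$$X(t,y)=x_0(y)+t\,u_0(x_0(y)).$$
Since $\bar c=0$ along each of these lines, $M=\nabla u$ and ${\bf n}=\nabla\bar c$ solve a closed system,
\begin{equation}\label{eq:ode}
\dot M+M^2+\kappa\,{\bf n}\otimes{\bf n}=0,\qquad \dot{\bf n}+M{\bf n}+\kappa({\rm Tr}\,M)\,{\bf n}=0 .
\end{equation}
We call its lifespan $T(y)$ the {\em waiting time}, and we write $T=T(0)$. Our second assumption is that the gradient blows up while the front does not focus:
\begin{description}
\item[(B)] $T<\infty$, and $X(T,\cdot)$ is an immersion at $y=0$.
\end{description}
For $t<T$, the map $X(t,\cdot)$ is always an immersion there, being the restriction of a flow map whose Jacobian solves $\dot F=MF$. The normal $\nu(t,y)$ is thus analytic up to $t=T$ and slightly beyond. We use the coordinates $(t,z,y)$ defined by
$$x=X(t,y)+z\,\nu(t,y).$$
Initially the gas lies in $z<0$.

\begin{prop}\label{p:lim}
Assume (A) and (B). Then (\ref{eq:sym}) has an analytic irrotational solution in a neighbourhood of the segment $\{z=0,\ y=0,\ 0\le t<T\}$. Along this segment, the limits
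$$\ell_1=\lim_{t\to T}\,(T-t)^{\frac{3-\gamma}{\gamma+1}}\,\partial_z(u\cdot\nu-\bar c),\qquad \ell_2=-\lim_{t\to T}\,(T-t)^3\,\partial_z^2\bar c$$
exist and are finite.
\end{prop}
These numbers are determined, through ODEs, by the derivatives of order at most two of $(\bar c_0,u_0)$ at $x_0$. The inequality $\ell_1>0$ says that the wave leaving the front is a rarefaction. The inequality $\ell_2>0$ says that the profile is concave when it breaks, so that it is steepest at the front.

\begin{thm}\label{th:main}
Let $d\ge1$ and $1<\gamma<3$. Assume (A), (B), $\ell_1>0$ and $\ell_2>0$. Then $T(y)$ is analytic near $y=0$, and for some $\delta>0$ the Cauchy problem for (\ref{eq:euler}) has a solution in the domain $0\le t<T+\delta$, $|y|<\delta$, $|z|<\delta$, with the following properties.
\begin{enumerate}
\item It is irrotational, continuous up to the front, and of class $C^1$ inside the gas. In particular it has no shock and conserves energy.
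\item Where $t<T(y)$, the front is $z=0$. The functions $\bar c,u$ are $C^\infty$ up to it, and it is not accelerated.
\item Where $t>T(y)$, the front is an analytic hypersurface
$$z=\tfrac12\,g(y)\,(t-T(y))^2+O\big((t-T(y))^3\big).$$
The functions $c^2,u$ are analytic up to it and $\nabla c^2\ne0$: the singularity is physical. The function $g$ is analytic and positive, with
$$g(0)=\frac{1+3\kappa}{(1+\kappa)^3\,\ell_2}\,.$$
\item The flow is $C^\infty$ inside the gas, except on one analytic characteristic hypersurface $\Sigma$, which leaves the front along $S=\{z=0,\ t=T(y)\}$.
\end{enumerate}
\end{thm}
We shall see that the hypotheses are stable under small analytic perturbations. We shall also see that if $\ell_1\ell_2\ne0$ and one of these numbers is negative, the gradient blows up inside the gas. The simple waves of \cite{JLM} belong to the borderline case $\ell_1=0$.

\subsection{Majorants}

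The following form of Cauchy's method will serve three times. Consider an algebra of functions with norms $\|\cdot\|_n$, $n\ge0$, such that $\|fg\|_{m+n}\le\|f\|_m\|g\|_n$ and $\|1\|_n\le1$. Let $W=\sum_{n\ge1}s^nW_n$ be a formal series whose coefficients are vectors over this algebra. A {\em derivation of order} $i\in\{0,1\}$ is a linear operator $\partial$ that maps $s^nW_n$ to $s^{n+i}W'$, with $\|W'\|_{n+i}\le Cn\|W_n\|_n$.

\begin{lemma}\label{l:maj}
Let $\cN=\sum s^n\cN_n$ be a finite sum of terms $F(s,W)$ and $F(s,W)\,\partial W$, where each $F$ is a power series that converges for the norm $\|\cdot\|_0$. Assume that every monomial of $\cN$ contains a factor $s$, or a derivation of order $1$, or two factors among $W$ and $\partial W$. If
\begin{equation}\label{eq:maj}
\|W_n\|_n\le C^n+C\|W_{n-1}\|_{n-1}+\frac Cn\,\|\cN_n\|_n\qquad(n\ge1,\ W_0=0),
\end{equation}
then $\|W_n\|_n\le C_1^n$ for some $C_1$.
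\end{lemma}

\bepr
Put $\theta=\sum\|W_n\|_ns^n$. In $\cN_n$, a factor $\partial W$ is bounded by $Cn$ times a coefficient of $\theta$ or of $s\theta$, and this $n$ is cancelled by the $1/n$ in (\ref{eq:maj}). Hence $\theta$ is majorized coefficientwise by $\Phi(s,\theta)$, where $\Phi$ is a convergent series with non-negative coefficients and $\Phi(0,0)=\Phi_\theta(0,0)=0$. By induction, $\theta$ is majorized by the analytic solution of $\Theta=\Phi(s,\Theta)$, $\Theta(0)=0$.
\enpr

We also recall Nagumo's form of the Cauchy inequality. If $f$ is holomorphic in the polydisc $|y|<\varrho\le1$ and $|f|\le(\varrho-|y|)^{-n}$, then $|\partial_{y_j}f|\le e(n+1)(\varrho-|y|)^{-n-1}$.

As a first application we prove the existence part of Proposition \ref{p:lim}. By a Galilean change, we may assume $X(t,0)\equiv0$. System (\ref{eq:sym}) reads $\partial_tW+{\cal B}(W,\nabla W)=0$ with ${\cal B}$ bilinear. Write $W=\sum_{n\ge0}W_n(t,x)$, with $W_n$ homogeneous of degree $n+1$ in $x$. Then $W_0$ is given by (\ref{eq:ode}), and for $n\ge1$
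$$\partial_tW_n+{\cal B}(W_0,\nabla W_n)+{\cal B}(W_n,\nabla W_0)=-\sum_{0<i<n}{\cal B}(W_i,\nabla W_{n-i}).$$
Let $|f|$ be the sum of the moduli of the coefficients of a polynomial $f$. On $[0,T']$ with $T'<T$, the linear part has norm at most $Cn$. With $\|f\|_n=\sup_te^{-C_0nt}|f|$ and $C_0$ large, Gronwall's inequality gives (\ref{eq:maj}). The sum is thus analytic in $x$, and also in $t$ by the Cauchy--Kovalevskaya theorem. Its vorticity solves a homogeneous linear transport equation, hence vanishes.

\subsection{The equations in the frame of the front}

Write $u=\nabla\phi$, with $\phi_t+\frac12|\nabla\phi|^2+h=0$. Subtract the free motion by setting
$$\phi=\phi^\flat+\psi,\qquad \phi^\flat=\phi_0+\tfrac t2|u_0|^2+z\,u_0\cdot\nu ,$$
where $\phi_0,u_0$ are evaluated at $x_0(y)$. The function $\phi^\flat$ is analytic up to $t=T$ and beyond. For $t<T$, it agrees with $\phi$ to first order on the front, so that $\psi=O(z^2)$.

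The Euclidean metric reads $dz^2+m_{ij}(t,z,y)\,dy^idy^j$. Greek indices run over $(z,y)$, and $\partial_t,\partial_\alpha$ now refer to the coordinates $(t,z,y)$. We put
$$q=\partial_t\psi,\qquad (p_\alpha)=(w,v)=(\partial_z\psi,\nabla_y\psi).$$
Bernoulli's law becomes
\begin{equation}\label{eq:bern}
q+H+h=0,\qquad H=\tfrac12w^2+\tfrac12m^{ij}v_iv_j+z\,b^jv_j+\tfrac12\Pi z^2 ,
\end{equation}
with $b^j,\Pi$ analytic in $(t,z,y)$. Indeed, the part of $H$ that is linear in $p$ is given by the vector $\nabla\phi^\flat-\partial_t(X+z\nu)$, which is orthogonal to $\nu$ and vanishes for $z=0$. The part that does not depend on $p$ is $O(z^2)$, because $\psi$ and $h$ are.

The material derivative is $D=\partial_t+w\partial_z+V^j\partial_j$, with $V^j=m^{ij}v_i+zb^j$. System (\ref{eq:sym}) reads
\begin{equation}\label{eq:frame}
Dp_\alpha+H_\alpha+c\,\partial_\alpha\bar c=0,\qquad D\bar c+c\,(m^{\alpha\beta}\partial_\alpha p_\beta+Q)=0 .
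\end{equation}
Here $H_\alpha$ is the derivative of $H$ at fixed $p$, and $Q(t,z,y,p)$ is analytic and affine in $p$. We denote by $\Pi_0(t,y)$ and $Q_0(t,y)$ the values of $\Pi$ and $Q$ at $z=0$, $p=0$.

\section{Flows that are smooth up to vacuum}\label{s:smooth}

Until Section \ref{ss:back}, we assume only (A) and (B).

\subsection{Characteristic coordinates}

Define two phases by
$$Ds_\pm=\pm c\,|\nabla s_\pm|,\qquad s_\pm=\bar c_0\quad\hbox{at }t=0 .$$
The bicharacteristics issued from $\Gamma(0)$ are particle paths. Since $c=0$ along them, the linearized equation for the position does not involve the variation of the covector, so that no caustic occurs there. Hence $s_\pm$ are analytic near the segment of Proposition \ref{p:lim}, and vanish to first order exactly on the front. The level sets of $s_+$ travel towards the vacuum, and those of $s_-$ away from it. We put
$$s=s_+,\qquad\sigma=s_-/s_+ .$$
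Then $\sigma$ is analytic, $\sigma=1$ at $t=0$, and on the front
\begin{equation}\label{eq:sigma}
D\log\sigma=-2|\nabla c|<0 .
\end{equation}
Thus $(s,\sigma,y)$ are analytic coordinates near the segment. The gas is $\{s>0\}$.

Let $\bar\partial_j$ be the derivative in $y_j$ at fixed $(s,\sigma)$, and $\bar\nabla=(\bar\partial_j)_j$. The fields
$$\partial_+=-\partial_\sigma,\qquad\partial_-=s\partial_s-\sigma\partial_\sigma$$
are tangent to the level sets of $s_+$ and $s_-$ respectively. Our unknowns are
$$Y=(t,\zeta,\omega,\chi,\upsilon)=\Big(t,\frac zs,\frac ws,\frac{\bar c}s,\frac vs\Big),\qquad P=s\bar\nabla Y,\qquad a_\pm=\partial_\pm t,\qquad e_\pm=\frac{\partial_\pm\bar c}s\,.$$
They are analytic at $s=0$, where $\upsilon=0$ and $P=0$. The symbol $\cO$ stands for an analytic function of $(s,y,Y,P)$, defined for $(s,\upsilon,P)$ small, that vanishes when $(s,\upsilon,P)=0$.

\begin{lemma}\label{l:first}
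With $f_\pm=-\Pi_0\zeta\mp\kappa Q_0\chi$, we have
\begin{eqnarray}
\label{eq:Z} s^{-1}\partial_\pm z&=&\lambda_\pm a_\pm,\qquad\lambda_\pm=\omega\pm\kappa\chi+\cO,\\
\label{eq:T} s^{-1}\partial_\pm w&=&\mp e_\pm+f_\pm a_\pm+\cO a_\pm+\cO e_\pm,\\
\label{eq:V} s^{-1}\partial_\pm v&=&\cO a_\pm+\cO e_\pm .
\end{eqnarray}
\end{lemma}

\bepr
Define $\lambda_\pm$ by the first equality in (\ref{eq:Z}). A level set of $s_\pm$ has the conormal
$$dz-s\lambda_\pm dt-\pi_jdy^j,\qquad \pi_j=\bar\partial_jz-\lambda_\pm\,s\bar\partial_jt .$$
The vector $\pi$ is linear in $P$. The level set is characteristic, which means that
$$\lambda_\pm=\omega-(m^{ij}\upsilon_i+\zeta b^j)\pi_j\pm\kappa\chi\sqrt{1+m^{ij}\pi_i\pi_j}\,.$$
The implicit function theorem yields (\ref{eq:Z}).

Let $n$ be the unit covector in the direction of $(1,-\pi)$, and $L=D\pm c\,n^\alpha\partial_\alpha$. Combining the equations (\ref{eq:frame}), we obtain
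\begin{equation}\label{eq:char}
n^\alpha Lp_\alpha\pm L\bar c\pm c\,(m^{\alpha\beta}-n^\alpha n^\beta)\partial_\alpha p_\beta\pm cQ+n^\alpha H_\alpha=0 .
\end{equation}
The fields $L$ and $c\,(m^{\alpha\beta}-n^\alpha n^\beta)\partial_\alpha$ are tangent to the level set, and their $y$-components are $s$ times analytic functions of $(s,y,Y,P)$. Any tangent field $\Theta$, with components $\Theta^t,\Theta^z,\Theta^j$, satisfies
$$a_\pm\Theta=(\Theta^t-\Theta^j\bar\partial_jt)\,\partial_\pm+a_\pm\Theta^j\bar\partial_j .$$
Multiply (\ref{eq:char}) by $a_\pm/s$. We find that $s^{-1}\partial_\pm w\pm e_\pm-f_\pm a_\pm$ is a linear combination of $a_\pm$, $e_\pm$, $s^{-1}\partial_\pm w$ and $s^{-1}\partial_\pm v$, with coefficients $\cO$.

Finally, the form $q\,dt+w\,dz+v\cdot dy$ is closed, whence
$$\partial_\pm v_j=a_\pm\bar\partial_jq+\bar\partial_jw\,\partial_\pm z-\bar\partial_jt\,\partial_\pm q-\bar\partial_jz\,\partial_\pm w .$$
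By (\ref{eq:bern}), $q$ is an analytic function of $(t,y,z,w,\bar c,v)$ that vanishes to second order in $(z,w,\bar c,v)$. Hence $s^{-1}\partial_\pm v$ is a linear combination of the same kind. Solving these two relations gives (\ref{eq:T}) and (\ref{eq:V}).
\enpr

We now close the system. Let $W=(\bA,\bB)$, where $\bA=(Y,P,a_-,e_-)$ and $\bB=(a_+,e_+)$.

\begin{lemma}\label{l:second}
We have
\begin{equation}\label{eq:W}
\partial_+\bA=F(s,y,W,s\bar\nabla W),\qquad\partial_-\bB=G(s,y,W,s\bar\nabla W),
\end{equation}
where $F$ and $G$ are analytic for $\chi\ne0$ and $(s,\upsilon,P)$ small, and affine in their last argument. When $s$, $\upsilon$, $P$ and $s\bar\nabla W$ vanish, the first component of $G$ is
\begin{equation}\label{eq:G}
a_+-k\,\frac{e_-a_++e_+a_-}\chi-Q_0\,a_+a_- ,
\end{equation}
and the second one is zero if in addition $a_+=a_-=0$.
\end{lemma}

\bepr
Lemma \ref{l:first} expresses $\partial_\pm Y$ in terms of $(s,y,W)$. The identities $\partial_+P=s\bar\nabla\partial_+Y$ and $\partial_-P=P+s\bar\nabla\partial_-Y$ then express $\partial_\pm P$ in the required form.

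Since $[\partial_-,\partial_+]=\partial_+$, $\partial_-s=s$ and $\partial_+s=0$, every function $f$ satisfies $\partial_-(s^{-1}\partial_+f)=\partial_+(s^{-1}\partial_-f)$. Applying these rules to $t$, $z$ and $\bar c$, we get
\begin{eqnarray}
\nonumber \partial_+a_-&=&\partial_-a_+-a_+,\qquad\qquad\partial_+e_-=\partial_-e_+,\\
\label{eq:comp} (\lambda_+-\lambda_-)\,\partial_-a_+&=&a_-\partial_+\lambda_--a_+\partial_-\lambda_+-\lambda_-a_+ .
\end{eqnarray}
Applied to $w$, they give
$$2\partial_-e_+=\partial_-(f_+a_+)-\partial_+(f_-a_-)+\cdots,$$
where the dots are derivatives of the $\cO$-terms in (\ref{eq:T}). As $\lambda_+-\lambda_-=2\kappa\chi+\cO$, these four relations can be solved for $\partial_-a_+$, $\partial_+a_-$, $\partial_-e_+$ and $\partial_+e_-$. This proves (\ref{eq:W}).

When $s$, $\upsilon$, $P$, $s\bar\nabla W$ vanish, so do $\partial_\pm s$, $\partial_\pm\upsilon$, $\partial_\pm P$, and the $\cO$-terms disappear. Then
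$$\partial_+\lambda_-=-(1+\kappa)e_++f_+a_+,\qquad\partial_-\lambda_+=(1+\kappa)e_-+f_-a_--\lambda_+ ,$$
and (\ref{eq:comp}) gives (\ref{eq:G}). The last assertion follows from the relation for $\partial_-e_+$.
\enpr

\subsection{The particles of the front}

Write $W=\sum_{n\ge0}s^nW_n(\sigma,y)$. We first study $W_0$. In this paragraph $s=0$, and a prime denotes $\partial_\sigma$. Equations (\ref{eq:Z}) read $\zeta'=\lambda_+t'$ and $\zeta-\sigma\zeta'=-\lambda_-\sigma t'$, so that $\zeta=2\kappa\chi\sigma t'$. In terms of
$$Z=\frac\zeta{\sigma^k},\qquad R=\omega+\chi,\qquad N=\frac{\omega-\chi}\sigma,$$
we have $2\chi=R-\sigma N$, and (\ref{eq:Z},\ref{eq:T}) become
\begin{equation}\label{eq:zero}
t'=\frac{\sigma^{k-1}Z}{2\kappa\chi},\qquad Z'=\frac{NZ}{2\kappa\chi},\qquad R'=f_+t',\qquad N'=\frac{f_-t'}\sigma\,.
\end{equation}
Let $\epsilon_0=\min(1,k-1)$. Because $k>1$, the right-hand sides are integrable at $\sigma=0$.

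\begin{lemma}\label{l:zero}
For $y$ in a complex neighbourhood of $0$, the solution of (\ref{eq:zero}) exists on $0<\sigma\le1$, with $\chi$ bounded away from zero, and is holomorphic in $y$. Uniformly as $\sigma\to0$,
$$(t,Z,R,N)=(T(y),Z_*,2\chi_*,2e_*)+O(\sigma^{\epsilon_0}).$$
For real $y$, we have $Z_*<0<\chi_*$.
\end{lemma}

\bepr
Take first $y=0$, and put $\alpha=\partial_zw=\omega/\zeta$ and $\beta=-\partial_z\bar c=-\chi/\zeta>0$. Since $\nabla u=\nabla^2\phi^\flat+\alpha\,\nu\otimes\nu$ on the front, $(\alpha,\beta)$ is unbounded as $t\to T$. Differentiating (\ref{eq:frame}) in $z$ gives
$$\dot\alpha+\alpha^2+\kappa\beta^2+\Pi_0=0,\qquad\dot\beta+(1+\kappa)\alpha\beta+\kappa Q_0\beta=0 .$$
With $J=\exp\int_0^t\alpha$, we have $\beta\asymp J^{-1-\kappa}$. The function $\alpha$ is bounded from above, so that $e^{-Ct}J$ decreases. Its limit is zero: otherwise $\beta$, then $\ddot J=-(\kappa\beta^2+\Pi_0)J$, then $\alpha=\dot J/J$ would be bounded.

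The quantity $I=J^2(\alpha^2-\beta^2)$ satisfies
$$\dot I=-\Pi_0\,\frac d{dt}J^2+2\kappa Q_0J^2\beta^2 .$$
Integrating the first term by parts, we get $|I|\le C+C\int_0^tJ^{-2\kappa}$. This is $o(J^{-2\kappa})$, by the monotonicity of $e^{-Ct}J$. Hence $\alpha/\beta\to-1$. Now
\begin{equation}\label{eq:beta}
\frac d{dt}\,\frac1\beta=-(1+\kappa)+(1+\kappa)\frac{\alpha+\beta}\beta+\frac{\kappa Q_0}\beta\,,
\end{equation}
so that $1/\beta\sim(1+\kappa)(T-t)$ and $J^{-2\kappa}\asymp(T-t)^{-1/k}$. The latter is integrable. Therefore $I$ is bounded and
$$\alpha+\beta=O(J^{-2}\beta^{-1})=O\big((T-t)^{1/k-1}\big).$$
Returning to (\ref{eq:beta}), we find $(1+\kappa)\int_0^t\beta=-\log(T-t)+O(1)$. By (\ref{eq:sigma}), $\sigma\asymp(T-t)^{1/k}$. From $\dot\zeta=(\alpha-\kappa\beta)\zeta$ we get $-\zeta\asymp T-t$. Hence $\chi\asymp1$ and $\omega-\chi=(\alpha+\beta)\zeta=O(\sigma)$.

Thus $\sigma\to0$, while $(t,Z,R,N)$ stays in a compact set on which $Z<0<\chi$. The right-hand sides of (\ref{eq:zero}) are $O(\sigma^{\epsilon_0-1})$, which gives the limit. The statement for nearby $y$ is the holomorphic dependence on parameters for an ODE with integrable coefficients. For real $y$, $\beta$ blows up as $\sigma\to0$, so the limit of $t$ is indeed $T(y)$.
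\enpr

At $s=0$ we have $a_+=-t'$, $a_-=\sigma a_+$, $e_+=-\chi'$ and $e_-=\chi-\sigma\chi'$. Therefore $W_0(\sigma)=W_0(0)+O(\sigma^{\epsilon_0})$, and
\begin{equation}\label{eq:corner}
\zeta=a_\pm=0,\qquad\omega=\chi=e_-=\chi_*,\qquad e_+=e_*\qquad\hbox{at }s=\sigma=0 .
\end{equation}

\subsection{Uniform convergence}

For each $\sigma>0$, the series $\sum s^nW_n$ converges near $s=0$. The next statement says that its radius does not shrink at the waiting time.

\begin{prop}\label{p:conv}
There are $s_0,\varrho_0>0$ such that $W$ extends continuously to the set $|s|\le s_0$, $0\le\sigma\le1$, $|y|\le\varrho_0$. The extension is holomorphic in $(s,y)$, and is $C^\infty$ for $\sigma>0$. The function $Y$ is $C^1$ up to $\sigma=0$.
\end{prop}

\bepr
Expand (\ref{eq:W}) about $W_0$. For $n\ge1$, we obtain linear ODEs
$$-\bA_n'=L_1W_n+\cN_n^{\bA},\qquad n\bB_n-\sigma\bB_n'={\sf M}\bB_n+L_2\bA_n+\cN_n^{\bB}.$$
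The matrices $L_1,L_2,{\sf M}$ are bounded functions of $(\sigma,y)$, independent of $n$. The series $\cN$ has the form required in Lemma \ref{l:maj}, with the unknown $W-W_0$ and the derivations $s\bar\partial_j$. The values at $\sigma=1$ are the Taylor coefficients of an analytic function. These ODEs define the $W_n$ for $0<\sigma\le1$ and $y$ in a fixed polydisc $|y|<\varrho$. We use the norms
$$\|f\|_n=\sup_{\sigma,y}\ e^{-C_0n(1-\sigma)}(\varrho-|y|)^n|f(\sigma,y)| ,$$
for which $s\bar\partial_j$ is a derivation of order $1$ by Nagumo's inequality.

By Lemma \ref{l:second} and (\ref{eq:corner}),
$${\sf M}=\begin{pmatrix}1-k&0\\ *&0\end{pmatrix}+O(\sigma^{\epsilon_0}).$$
The limit matrix has the distinct eigenvalues $1-k<0$ and $0$, and the error is integrable for $d\sigma/\sigma$. The propagator of $-\sigma\bB'={\sf M}\bB$ from $\sigma'$ to $\sigma\le\sigma'$ is thus uniformly bounded. Duhamel's formula gives
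$$|\bB_n(\sigma)|\le C|\bB_n(1)|+C\int_\sigma^1\Big(\frac\sigma{\sigma'}\Big)^n\big(|\bA_n|+|\cN_n|\big)\frac{d\sigma'}{\sigma'}\,.$$
Integrating also the equation for $\bA_n$, we obtain, with $C$ independent of $C_0$,
$$\|\bB_n\|_n\le C^n+\frac Cn\big(\|\bA_n\|_n+\|\cN_n\|_n\big),\qquad\|\bA_n\|_n\le C^n+\frac C{C_0n}\big(\|W_n\|_n+\|\cN_n\|_n\big).$$
These bounds hold pointwise in $y$ and on every interval $[\sigma_1,1]$, where the suprema are finite. For $C_0$ large we can therefore absorb $\|W_n\|_n$, and (\ref{eq:maj}) follows. By Lemma \ref{l:maj}, the series converges uniformly for $|s|\le s_0$ and $|y|\le\varrho/2$.

By induction on $n$, each $W_n$ has a limit as $\sigma\to0$, locally uniformly in $y$. Indeed $\cN_n$ has one, $\bA_n'$ is bounded, and the limit of $\bB_n$ follows from Duhamel's formula. The equation then shows that $\sigma\bB_n'\to0$. Hence $W$ is continuous up to $\sigma=0$, and so is $\partial_\sigma\bA$. For $\sigma>0$, (\ref{eq:W}) expresses $\partial_\sigma W$ through $W$ and its derivatives in $(s,y)$, which gives the $C^\infty$ regularity.
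\enpr

For each $\sigma>0$, the extension agrees near $s=0$, $y=0$ with the analytic solution we started from. By analytic continuation in $(s,y)$, it satisfies every analytic identity that the latter satisfies. This applies to Lemma \ref{l:first}, to the definitions of $a_\pm,e_\pm$, and to (\ref{eq:frame}) multiplied by the Jacobian of the change of variables. It also applies to $d\psi=q\,dt+w\,dz+v\cdot dy$, where $\psi$ is extended by integrating in $s$ from $s=0$. By continuity, these identities hold at $\sigma=0$ too.

\subsection*{The two limits}

On $\sigma=0$ we have $\partial_-=s\partial_s$. Write there
$$t=T(y)+t_1(y)\,s+O(s^2).$$
Then $a_-=t_1s+O(s^2)$. By (\ref{eq:corner}), $\partial_+\lambda_-=-(1+\kappa)e_*$ and $\partial_-\lambda_+=0$ at $s=\sigma=0$. The terms of lowest order in (\ref{eq:comp}) and (\ref{eq:Z}) give
\begin{equation}\label{eq:one}
a_+=-\frac{e_*}{\chi_*}\,t_1s+O(s^2),\qquad z=\frac{1-\kappa}2\,\chi_*t_1s^2+O(s^3)\qquad\hbox{on }\sigma=0 .
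\end{equation}

We can now finish the proof of Proposition \ref{p:lim}. Along the front, (\ref{eq:zero}) gives
$$T-t\sim\frac{|Z_*|\,\sigma^k}{(1+\kappa)\chi_*},\qquad\partial_z(u\cdot\nu-\bar c)=\frac{\omega-\chi}\zeta=\sigma^{1-k}\frac NZ\,.$$
Since $1-\frac1k=\frac{3-\gamma}{\gamma+1}$, the limit $\ell_1$ exists, and it is a positive multiple of $-e_*$.

For $\ell_2$, write $t=t^0+st^1+\cdots$, and likewise for $\zeta$ and $\chi$, the coefficients being functions of $\sigma$. At fixed $t$, eliminating $\sigma$ gives $z=s\zeta^0+s^2z_2+\cdots$ and $\bar c=s\chi^0+s^2c_2+\cdots$, with
$$z_2=\zeta^1-t^1\frac{(\zeta^0)'}{(t^0)'},\qquad c_2=\chi^1-t^1\frac{(\chi^0)'}{(t^0)'},\qquad(\zeta^0)^3\,\partial_z^2\bar c=2(\zeta^0c_2-\chi^0z_2).$$
As $\sigma\to0$, we have $\zeta^0/(t^0)'=2\kappa\chi^0\sigma\to0$, so that $\zeta^0c_2\to0$. Moreover $(\zeta^0)'/(t^0)'\to(1+\kappa)\chi_*$, so that $z_2\to-\frac12(1+3\kappa)\chi_*t_1$ by (\ref{eq:one}). Since $\zeta^0\sim-(1+\kappa)\chi_*(T-t)$, we conclude that
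\begin{equation}\label{eq:l2}
\ell_2=\frac{1+3\kappa}{(1+\kappa)^3}\,\frac{t_1}{\chi_*}\,.
\end{equation}

The coefficients $W_0,W_1$ depend continuously on finitely many derivatives of the data, through ODEs on $[0,1]$. The hypotheses of Theorem \ref{th:main} are therefore stable under small analytic perturbations.

\subsection{Back to the physical space}\label{ss:back}

From now on $\ell_1,\ell_2>0$, that is $e_*<0<t_1$ for small real $y$. The coefficients of order zero of $a_\pm$ are positive for $\sigma>0$. By (\ref{eq:one}), those of order one are positive near $\sigma=0$. Reducing $s_0$ and $\varrho_0$, we obtain
$$a_+>0,\quad a_->0,\quad\lambda_+>\lambda_-,\quad\chi>0\qquad\hbox{for }0<s\le s_0,\ 0\le\sigma\le1 .$$

Fix $y$. Along each line $s={\rm cst}$, the time increases from $0$ to $t(s,0,y)$ as $\sigma$ decreases from $1$ to $0$. This final time is an increasing function of $s$. At fixed $t$, the values of $s$ that occur thus form an interval, on which
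$$s\,\frac{\partial z}{\partial s}\Big|_t=\partial_-z-\frac{a_-}{a_+}\,\partial_+z=s(\lambda_--\lambda_+)\,a_-<0 .$$
Hence $(s,\sigma,y)\mapsto(t,z,y)$ is one-to-one for $s>0$, and is a $C^1$-diffeomorphism up to $\sigma=0$. Let $\Sigma$ be the image of $\{\sigma=0\}$. It is a characteristic hypersurface. For a fixed $(t,y)$, the upper end of the range of $z$ is $z=0$ if $t\le T(y)$, and lies on $\Sigma$ otherwise. The lower end is reached at $s=s_0$. It is negative for $0\le t\le T(y)$, and hence less than some $-\delta$ up to the time $T+\delta$.

We have thus solved the Euler equations in the part of the domain of Theorem \ref{th:main} that lies below $\{z=0,\ t\le T(y)\}\cup\Sigma$. The potential, denoted by $\psi^-$, is $C^\infty$ inside and $C^2$ up to $\Sigma\setminus S$. The flow is smooth up to the front for $t<T(y)$, because the Jacobian $-t'\zeta$ does not vanish at $s=0$, $\sigma>0$. It is continuous at $S$, because $s\to0$ there.

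Suppose instead that $\ell_1\ell_2\ne0$ and that one of these numbers is negative. By (\ref{eq:one}), one of $a_\pm$ is then negative on $\sigma=0$ for small $s>0$, while both are positive at $\sigma=1$. Along each line $s={\rm cst}$, one of them has a first zero, at a value of $\sigma$ that tends to $0$ with $s$. There the derivative $se_\pm/a_\pm$ of $\bar c$ along a characteristic curve becomes infinite. This is the blow-up inside the gas announced after Theorem \ref{th:main}.

\section{Physical singularity}\label{s:phy}

\subsection{A degenerate Goursat problem}

Put $\tau=t-T(y)$ and $g=\chi_*/t_1>0$. Along $\Sigma$ we have $\tau=t_1s+O(s^2)$. By Proposition \ref{p:conv}, $\Sigma$ is a graph $z=\Xi(\tau,y)$, $\tau\ge0$. The function $\Xi$ and the traces of $\psi^-,w,\bar c$ are analytic in a full neighbourhood of $(\tau,y)=0$. By (\ref{eq:corner}) and (\ref{eq:one}),
$$\Xi=\frac{1-\kappa}2\,g\tau^2+O(\tau^3),\qquad w=g\tau+O(\tau^2),\qquad\bar c=g\tau+O(\tau^2),\qquad v=O(\tau^2).$$
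We use the coordinates $(\tau,\xi,y)$ with $\xi=z-\Xi$, and we define
$$\bar\psi=\psi^-|_\Sigma+\xi\,w|_\Sigma .$$
Let us give the degree $1$ to $\tau$ and the degree $2$ to $\xi$. Integrating $d\psi^-=(q+w\Xi_\tau)\,d\tau$ along $\Sigma$, we find that the part of lowest degree in $\bar\psi$ is
$$\psi_3=g\,\xi\tau+\frac{1-3\kappa}6\,g^2\tau^3 .$$
For this potential, $w=g\tau$ and $-\partial_t\psi-\frac12w^2$ equals, at leading order,
\begin{equation}\label{eq:h0}
h_0=g\Big(\frac\kappa2\,g\tau^2-\xi\Big).
\end{equation}
It describes a gas in uniformly accelerated motion.

For a potential flow, the Euler system reduces to the quasi-linear equation
$$\cE(\psi):=Dh+2\kappa h\,(m^{\alpha\beta}\partial_\alpha p_\beta+Q)=0,\qquad h:=-q-H ,$$
which makes sense whatever the sign of $h$.

\begin{prop}\label{p:goursat}
There is a function $\varphi$, analytic near the origin and divisible by $\xi^2$, such that $\cE(\bar\psi+\varphi)=0$.
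\end{prop}

\bepr
The functions $\psi^-$ and $\bar\psi$ have the same derivatives of order at most two on $\Sigma$, except $\partial_\xi^2$. The coefficient of this derivative in $\cE$ vanishes on $\Sigma$, which is characteristic. By analyticity in $(\tau,y)$, we infer that
\begin{equation}\label{eq:div}
\xi^2\hbox{ divides }\varphi\quad\Longrightarrow\quad\xi\hbox{ divides }\cE(\bar\psi+\varphi).
\end{equation}

Replace $(\tau,\xi,\psi)$ by $(\eta\tau,\eta^2\xi,\eta^3\psi)$. Then $w$ has order $\eta$, and $z,v,V,h$ have order $\eta^2$. The operators $\partial_t,\partial_j$ have order $\eta^{-1}$, and $\partial_z$ has order $\eta^{-2}$. Hence $\eta^{-1}\cE$ is analytic in $\eta$, and the derivatives in $y$ enter it only through $\eta\nabla_y$. At $\eta=0$ it reduces to the one-dimensional expression
$$\partial_th+w\,\partial_zh+2\kappa h\,\partial_zw,\qquad h=-\partial_t\psi-\tfrac12w^2,$$
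in which $\partial_z=\partial_\xi$ and $\partial_t=\partial_\tau-(1-\kappa)g\tau\partial_\xi$. The latter vanishes at $\psi_3$. Its linearization there is $-\cL$, where
$$\cL=(\partial_\tau+\kappa g\tau\partial_\xi)^2+g\,\partial_\xi-2\kappa h_0\,\partial_\xi^2=\partial_\tau^2+2\kappa g\,(\tau\partial_\tau+\xi\partial_\xi+k)\,\partial_\xi .$$
We look for $\varphi=\sum_{n\ge1}\eta^n\varphi_n$, where $\varphi_n$ is a polynomial in $(\tau,\xi)$, homogeneous of degree $n+3$, whose coefficients are holomorphic in $|y|<\varrho$. The equation reads
\begin{equation}\label{eq:rec}
\cL\varphi_n=\cN_n ,
\end{equation}
where $\cN_n$ is the part of degree $n+1$ in $\cE(\bar\psi+\varphi_1+\cdots+\varphi_{n-1})$.

For a polynomial $f=\sum f_{rl}(y)\tau^r\xi^l$ and a small $\epsilon>0$, put
$$|f|=\sum\epsilon^l\binom{r+l}l^{-1}|f_{rl}(y)|,\qquad\|f\|_n=\sup_y\,(\varrho-|y|)^n|f| .$$
These norms are submultiplicative, because $\binom{r+l}l\binom{r'+l'}{l'}\le\binom{r+r'+l+l'}{l+l'}$. The derivative $\partial_\tau$ multiplies the norm of the monomial $\tau^r\xi^l$ by at most $r+l$. If $l\ge1$, the derivative $\partial_\xi$ multiplies it by exactly $(r+l)/\epsilon$, and the operator $\tau\partial_\tau+\xi\partial_\xi+k$ then multiplies it by $r+l-1+k\ge r+l$. Distinct monomials have distinct images. For $\epsilon$ small, the second term of $\cL$ thus dominates the first one, and
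$$|\cL f|\ge C^{-1}n^2|f|$$
for every $f$ that is homogeneous of degree $n+3$ and divisible by $\xi$.

These $f$ form a space of the same dimension as the space of homogeneous polynomials of degree $n+1$. Hence (\ref{eq:rec}) has a unique solution divisible by $\xi$. Suppose that $\xi^2$ divides $\varphi_1,\dots,\varphi_{n-1}$. Then $\xi$ divides $\cN_n$ by (\ref{eq:div}). On $\xi=0$, (\ref{eq:rec}) reduces to $(\tau\partial_\tau+k)\partial_\xi\varphi_n=0$, so that $\xi^2$ divides $\varphi_n$ too.

There remains to prove convergence. Put $W=(\partial_\tau\varphi,\partial_\xi\varphi,\eta\nabla_y\varphi)$. The operators $\partial_\tau$, $\partial_\xi$ and $\eta\partial_{y_j}$ are derivations, and $\cN$ has the form required in Lemma \ref{l:maj}, with $\eta$ in the role of $s$. Since $n\|\varphi_n\|_n\le C\|\partial_\xi\varphi_n\|_n$, Nagumo's inequality gives
$$\|W_n\|_n\le Cn\|\varphi_n\|_n+Cn\|\varphi_{n-1}\|_{n-1}\le\frac Cn\|\cN_n\|_n+C\|W_{n-1}\|_{n-1}.$$
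Lemma \ref{l:maj} yields $\|\varphi_n\|_n\le C_1^n$. As the weights of the monomials in $\varphi_n$ are at least $(\epsilon/2)^{n+3}$, the series $\sum\varphi_n$ converges near the origin.
\enpr

\subsection{End of the proof of Theorem \ref{th:main}}

Let $\psi^+=\bar\psi+\varphi$. Its enthalpy is analytic, and equals $h_0$ up to terms of degree at least $3$. In particular $\partial_zh<0$ near $S$. By (\ref{eq:h0}), the set $\{h=0\}$ is an analytic graph
$$z=\Xi+\tfrac\kappa2\,g\tau^2+O(\tau^3)=\tfrac12\,g\tau^2+O(\tau^3).$$
For small $\tau>0$ it lies above $\Sigma$, and $h>0$ in between. The equation $\cE=0$ shows that $Dh=0$ on this graph, which therefore moves with the fluid. It is a front with a physical singularity. Formula (\ref{eq:l2}) gives the value of $g(0)$.

We define the flow by $\psi^-$ below $\Sigma$, by $\psi^+$ between $\Sigma$ and the new front, and we put vacuum beyond. The gradients of $\psi^\pm$ agree on $\Sigma$, so that the flow is continuous.

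It remains to show that it is $C^1$ across $\Sigma\setminus S$, that is, that the traces $\mu^\pm$ of $\partial_\xi^2\psi^\pm=\partial_zw$ agree. On the lower side,
$$\mu^-=\frac1{s(\lambda_+-\lambda_-)}\Big(\frac{\partial_+w}{a_+}-\frac{\partial_-w}{a_-}\Big)\Big|_{\sigma=0}.$$
By (\ref{eq:T}) and (\ref{eq:one}), both quotients in the bracket are analytic in $(s,y)$ and equal $g$ at $s=0$. Hence $\mu^-$ is analytic near $(\tau,y)=0$, as is $\mu^+$.

Now divide the equation $\cE(\psi^\pm)=0$ by $\xi$, and let $\xi\to0$ in the sense of distributions in $(\tau,y)$, for $\tau>0$. This requires only that $\psi^\pm$ be $C^2$ up to $\Sigma$. Indeed, the coefficients of the equation are $C^1$, that of $\partial_\xi^2$ vanishes on $\Sigma$, and the other second derivatives of $\psi^\pm-\bar\psi$ tend to zero. We find that $\mu^+$ and $\mu^-$ satisfy the same equation, namely
$$\partial_\xi\,\cE\big(\bar\psi+\tfrac12\mu\,\xi^2\big)\big|_{\xi=0}=0 .$$
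By the degree count in the proof of Proposition \ref{p:goursat}, the coefficient of $\tau^r$ in this equation determines $2\kappa g\,(r+1+k)\mu_r$ in terms of $\mu_0,\dots,\mu_{r-1}$, where $\mu=\sum\mu_r(y)\tau^r$. It has thus only one analytic solution, and $\mu^+=\mu^-$.

Finally, the densities and fluxes of mass, momentum and energy vanish continuously at the front. The corresponding conservation laws therefore hold across it in the sense of distributions.
\enpr

\subsection*{Examples}

\paragraph{A gas released from rest.} Let ${\cal H}$ be the sum of the principal curvatures of $\Gamma(0)$, counted positively for a convex domain, and let $B$ be Euler's Beta function.

\begin{thm}\label{th:rest}
Assume (A) with $u_0\equiv0$. Then (B) holds, $\ell_1>0$, and
$$T(y)=\frac{B(k,\frac12)}{2\,|\nabla c_0|}\,.$$
There is a constant $\mu_\gamma$, which depends only on $\gamma$, such that $\ell_2>0$ if and only if
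\begin{equation}\label{eq:g}
-\kappa\,\frac{\partial_z^2c_0}{|\nabla c_0|^3}+\mu_\gamma\,\frac{\cal H}{|\nabla c_0|^2}>0\qquad\hbox{at }x_0 .
\end{equation}
In that case the front stays at rest until the time $T(y)$, and then starts with an acceleration whose inverse is the left-hand side of (\ref{eq:g}).
\end{thm}

\bepr
Here $b=0$, $\Pi=0$ and $Q_0=0$. Put $\beta_0=|\nabla\bar c_0|$. The solution of (\ref{eq:zero}) is
$$R=1,\qquad N=-1,\qquad\chi=\frac{1+\sigma}2,\qquad Z=-\frac1{\beta_0}\Big(\frac2{1+\sigma}\Big)^{1/\kappa}.$$
Hence $e_*<0$. Since $1/\kappa=2k-1$,
$$T=\frac{2^{2k-1}}{\kappa\beta_0}\int_0^1\frac{\sigma^{k-1}\,d\sigma}{(1+\sigma)^{2k}}=\frac{2^{2k-2}B(k,k)}{|\nabla c_0|}=\frac{B(k,\frac12)}{2\,|\nabla c_0|}\,.$$

We turn to the terms of order one in $s$. We have $v=O(s^2)$ and $Q={\cal H}w+O(s^2)$. In the proof of Lemma \ref{l:first}, the other terms that involve $\upsilon$ or $P$ are now of relative order $s^2$. Up to such errors, the equations are
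$$\partial_\pm z=(w\pm\kappa\bar c)\,\partial_\pm t,\qquad\partial_\pm(w\pm\bar c)=\mp\kappa{\cal H}\,\bar c\,w\,\partial_\pm t .$$
At $\sigma=1$ we have $t=0$, $w=0$, $\bar c=s$ and $z=-s/\beta_0+\frac12\beta_0^{-3}\,\partial_z^2\bar c_0\,s^2+O(s^3)$. The terms of order one thus solve a linear ODE, with data proportional to $\partial_z^2\bar c_0$ and a source proportional to ${\cal H}$.

If ${\cal H}=0$, the solution consists in adding $\theta w$ to $t$ and $\frac\theta2(w^2-\kappa\bar c^2)$ to $z$, leaving $w,\bar c$ unchanged. This preserves the equations because $\partial_\pm\bar c=\mp\partial_\pm w$. The initial data require $\theta=-\partial_z^2\bar c_0/(\kappa\beta_0^3)$, and then $t_1/\chi_*=\theta$. This is the first term in (\ref{eq:g}). By scaling, the source contributes to $t_1/\chi_*$ a constant multiple of ${\cal H}/\beta_0^2$. We conclude with (\ref{eq:l2}) and $g=\chi_*/t_1$.
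\enpr

The product $T\,|\nabla c_0|$ equals $\frac23$ for $\gamma=\frac53$, $\frac8{15}$ for $\gamma=\frac75$, and $\frac\pi4$ for shallow water. It does not depend on the dimension or on the shape of the front. Condition (\ref{eq:g}) holds on any front as soon as $c_0$ is concave enough in the normal direction.

\paragraph{Bounded clouds.} Let $X_*=(T,X(T,0))$.

\begin{cor}\label{c:cloud}
Consider a flow of bounded support which is smooth up to vacuum for $t\le T$, except at $X_*$. Assume that its data satisfy the hypotheses of Theorem \ref{th:main} at $x_0$, and that no other part of the gas reaches $X_*$. Then the flow extends beyond $T$ as a continuous solution, of class $C^1$ inside the gas. Its front has a physical singularity on the patch $\{T(y)<t\}$ and is not accelerated outside the closure of this patch. Such flows exist in every dimension.
\end{cor}

\bepr
For the flow of Theorem \ref{th:main}, the wave speeds in the $y$-directions are $O(s)$, and the hypersurfaces $s={\rm cst}$ are characteristic. Hence, for small $s_1$ and suitable $C$, the set $\{0\le s\le s_1,\ |y|+Cs_1t\le\delta/2,\ t<T\}$ is a domain of determinacy for the symmetric system (\ref{eq:sym}). Both flows therefore agree near $X_*$ for $t\le T$. In particular $T(y)>T$ for small $y\ne0$.

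Modify the state at time $T$ within a small ball of radius $r$ about $X(T,0)$, so that it becomes smooth, and extend it smoothly across the front. Solve (\ref{eq:sym}) for a short time, by the standard theory \cite{Daf}. By finite propagation speed, this solution agrees in the gas with that of Theorem \ref{th:main} near the sphere of radius $2r$. We use the former outside this sphere and the latter inside.

To get examples, apply Theorem \ref{th:rest} to a datum for which (\ref{eq:g}) holds and $|\nabla c_0|$ has a strict maximum along $\Gamma(0)$ at $x_0$. At time $T$, the local flow is smooth except at $X_*$. Complete it into a bounded cloud with no other singularity, and carry out the same gluing backward in time. Then take an initial time slightly less than $T$.
\enpr

Reversing time in these examples, we obtain shock-free flows whose physical singularity disappears in finite time.

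\subsection*{Open problems}

Theorem \ref{th:main} is local in time, and we use analyticity to control the derivatives along the front. An extension to $C^\infty$ data would require energy estimates that are uniform as $\sigma\to0$. We have not treated flows with vorticity, nor exponents $\gamma\ge3$, for which (\ref{eq:zero}) is no longer integrable at $\sigma=0$ in general. Nor have we discussed the uniqueness of the continuation among weak solutions.

When $\ell_1$ or $\ell_2$ is negative, we expect a shock to form next to the front. Does the front accelerate in this case too, and according to which law?

\end{document}
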